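\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}_F}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\pf}{{\sc Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}{\bf Supersingular Hecke modules which occur in no representation of $\GL_n(\Qp)$}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
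\end{center}

\begin{abstract} Let $I_0$ be a pro-$p$-Iwahori subgroup of $\GL_n(\Qp)$, $n\ge3$. We exhibit simple supersingular modules over the mod $p$ Hecke algebra of $I_0$ which do not embed into $V^{I_0}$ for any smooth representation $V$. For $n=3$ we determine all of them: they make up one half of the simple supersingular modules. Some of them arise from explicit Hecke lattices in degenerate principal series representations, and these representations turn out to be locally unitary without admitting an invariant norm. Irreducible smooth representations with this last property exist over every finite extension of $\Qp$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Qp$ with residue field ${\mathbb F}_q$, let $G=\GL_n(F)$ and let $I_0$ be a pro-$p$-Iwahori subgroup of $G$. Taking $I_0$-invariants turns a smooth $G$-representation into a Hecke module. We are concerned with two problems which ask whether a structure found on the Hecke side can be realized on the side of $G$.

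The first one is in characteristic $p$. Let $X={\rm ind}_{I_0}^G\overline{\mathbb F}_p$ and let $\cH$ be the Hecke algebra acting on it. {\it Does every simple $\cH$-module $M$ embed into $V^{I_0}$ for some smooth $G$-representation $V$? Equivalently, is $X\otimes_{\cH}M$ always non-zero?} For $n=2$ the answer is positive by Pa\v{s}k\={u}nas \cite{pas}; for $\GL_2(\Qp)$ see also \cite{ol1}. The functor $X\otimes_{\cH}(.)$ is compatible with parabolic induction (\cite{ov}, \cite{ahv}), so the essential case is that of a supersingular $M$. These modules are classified (\cite{vi1}, \cite{ol2}), and for $F=\Qp$ those of dimension $n$ correspond bijectively to the irreducible $n$-dimensional mod $p$ Galois representations (\cite{gk3}). For $n\ge3$ the problem has, to our knowledge, remained open.

The second one is in characteristic $0$. Let $K$ be a finite extension of $\Qp$ with ring of integers $\fo$. An admissible $G$-representation $V$ over $K$ is {\it locally unitary} (or locally integral) if for every compact open subgroup $J$ the space $V^J$ contains an $\fo$-lattice stable under the integral Hecke algebra of $J$. This is necessary for the existence of a $G$-invariant norm, and Dat \cite{dat} characterized it in terms of exponents. {\it Does every irreducible locally unitary $V$ admit a $G$-invariant norm?} For this question of Dat and Vign\'eras see \cite{dat} and the survey \cite{vi3}. It is the smooth analogue of the Breuil--Schneider conjecture \cite{bs}. Positive results on the one or the other are found in \cite{vi2}, \cite{aks} for $n=2$, and in \cite{gk2}, \cite{ceg}, \cite{pyv} for general $n$.

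We show that both questions have a negative answer for every $n\ge3$. For $F=\Qp$ we attach to a simple supersingular module a {\it level} in $\{1,\ldots,n-1\}$. Our results are the following.
\begin{itemize}
\item If $F=\Qp$ and $n\ge3$, then $X\otimes_{\cH}M=0$ for every simple supersingular $M$ of level one (Theorem \ref{levelone}).
\item If $F=\Qp$ and $n=3$, then $X\otimes_{\cH}M\ne0$ for all the other simple supersingular $M$ (Theorem \ref{leveltwo}).
\item Let $V(\eta,\gamma)$ be the degenerate principal series representation on ${\mathbb P}^{n-1}(F)$ defined in section \ref{lat1}. For $|q|<|\gamma|<1$ it is absolutely irreducible and locally unitary. If $n\ge3$, $F=\Qp$ and $\eta$ is tame, it has no invariant norm in this entire range (Theorem \ref{nonorm}). For $n\ge3$ and arbitrary $F$ and $\eta$ it has none if $|\gamma|$ is close enough to $1$ (Theorem \ref{general}).
\end{itemize}
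The $V(\eta,\gamma)$ are not generic, so there is no conflict with the Breuil--Schneider conjecture.

Our starting point is the method of Gro{\ss}e-Kl\"onne \cite{gk1}. He rescales the Bruhat basis of $V^{I_0}$, for a locally unitary tame principal series $V$, by means of a function $\nabla$ on the Weyl group, and obtains a Hecke lattice $L_\nabla$ whose reduction can be written down. We apply this to the degenerate series and use it as an obstruction. The reduction of $L_\nabla$ has level one, and therefore the $\fo[G]$-module generated by $L_\nabla$ is divisible. The reason why level one is impossible is that the configuration of all points and lines in ${\mathbb P}^2(\Fp)$ does not lift to $\Z/p^2$.

Our description of $X\otimes_{\cH}M$ by functions on chambers is in the spirit of the sheaves of Ronan and Smith \cite{rs}. That balls of radius two distinguish the buildings over ${\mathbb Q}_2$ and ${\mathbb F}_2((t))$ goes back to Tits \cite{tits}. Flatness of $X$ for $n=3$ is the subject of the preprint \cite{os}, which asserts that the Iwahori component of $X$ is projective if $q=p$. We neither use nor confirm that assertion. By Theorem \ref{levelone}, for $F=\Qp$ this component is in any case not faithfully flat.

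The paper is organized as follows. Section \ref{flags} is about functions on the flags in $\Fp^3$. In section \ref{sup1} we define the level and treat level one, and in section \ref{sup2} we treat level two for $n=3$. Section \ref{lat1} contains the lattices $L_\nabla$ and the application to invariant norms over $\Qp$. Section \ref{lat2} deals with general $F$; it does not depend on sections \ref{flags}--\ref{sup2}.

\section{Functions on flags}
\label{flags}

Let $k$ be a field of characteristic $p$. By a {\it form} on an $\Fp$-vector space we mean a homogeneous polynomial with coefficients in $k$, or the function it defines on non-zero vectors. A form of degree $\le p$ on $\Fp^2$ is determined by this function.

Let $E_a$ be the $(p+1)$-dimensional space of functions $f:\Fp^2-\{0\}\to k$ with $f(zx)=z^af(x)$ for $z\in\Fp^\times$. Summation over ${\mathbb P}^1(\Fp)$ gives a perfect pairing between $E_a$ and $E_{-a}$. Put $\epsilon(p-1)=-1$, and $\epsilon(a)=0$ for $0\le a<p-1$.

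\begin{lem}\label{line} Let $0\le a\le p-1$.

(a) The forms of degree $a$ and the forms of degree $p-1-a$ are orthogonal complements of each other.

(b) An $f\in E_a$ is a form of degree $a$ if and only if $\sum_{b\in\Fp}f(y+bx)=\epsilon(a)f(x)$ whenever $\det(x,y)=1$.
\end{lem}

\pf A monomial of degree $p-1$ has sum zero over ${\mathbb P}^1(\Fp)$. Since $(a+1)+(p-a)=p+1$, we get (a). The relation in (b) says that $f$ is orthogonal to $\det(x,.)^{p-1-a}$. For varying $x$ these powers span the forms of degree $p-1-a$.\epf

Let ${\mathcal X}$ be the set of pairs $(x,\xi)$ where $x\in\Fp^3$ and $\xi\in(\Fp^3)^*$ are non-zero and $\xi(x)=0$. A {\it flag} is such a pair up to scaling of $x$ and of $\xi$. We write $x\wedge y=\det(x,y,.)$. Through $g\mapsto(ge_1,ge_1\wedge ge_2)$ we identify ${\mathcal X}$ with the quotient of $\SL_3(\Fp)$ by the upper unipotent group.\medskip

{\bf Definition:} Let $0\le a,b\le p-1$. A function $f:{\mathcal X}\to k$ has {\it bidegree} $(a,b)$ if for each $\xi$ it is a form of degree $a$ in $x\in\ker\xi$, and for each $x$ it is a form of degree $b$ in $\xi\in x^\perp$.\medskip

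Such an $f$ is determined by its values on $\{x_1\xi_3\ne0\}$. Indeed, a binary form of degree $\le p-1$ is determined by its values on $p$ lines. This yields first the values with $x_1\ne0$, then those with $\xi\notin\Fp e_1^*$, and then all of them.

\begin{pro}\label{poly} If $a+b\le p-1$, then every function $f$ of bidegree $(a,b)$ is given by a bihomogeneous polynomial of bidegree $(a,b)$. These functions form a space of dimension $d(a,b)=\frac12(a+1)(b+1)(a+b+2)$.
\end{pro}

\pf For $w,\ell\in\Fp e_2\oplus\Fp e_3$ with $\ell\ne0$ put
$$Q(w,\ell)=f(e_1+w,(e_1+w)\wedge\ell).$$
We view $Q$ as a polynomial which is homogeneous of degree $b$ in $\ell$ and of degree $<p$ in each coordinate of $w$. Replacing $w$ by $w+s\ell$ does not change $(e_1+w)\wedge\ell$. Therefore
\begin{gather}Q(w+s\ell,\ell)=f(\ell,(e_1+w)\wedge\ell)\,s^a+\mbox{ lower powers of }s\label{along}\end{gather}
as a function of $s\in\Fp$. For fixed $\ell$ the coefficient of $s^a$ is a polynomial function of degree $\le b$ in $w$. Put $D=\sum_i\ell_i\partial/\partial w_i$ and $D'=\sum_iw_i\partial/\partial\ell_i$.

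Step 1: {\it $D^a$ is injective on polynomials of bidegree $(a+b,b)$ in $(w,\ell)$.}

On these polynomials $(D')^aD^a$ is given by an integer matrix. Over ${\mathbb Q}$ the operators $D,D'$ generate an action of ${\mathfrak sl}_2$, and we are looking at the space of weight $a$ in a sum of irreducible modules of highest weights $a+2j$ with $0\le j\le b$. So the eigenvalues are the numbers $((a+j)!/j!)^2$. They are prime to $p$.

Step 2: {\it $Q$ has total degree $\le a+b$ in $w$.}

Write $\Delta_y$ for the difference operator in $w$ with increment $y$. If a polynomial has positive total degree in $w$, and degree $<p$ in each coordinate, then $\Delta_{e_2}$ or $\Delta_{e_3}$ lowers this total degree by exactly one. So if the claim fails, a non-empty product of these operators turns $Q$ into a polynomial $Q'$ of degree exactly $a+b$ in $w$. Let $P\ne0$ be its part of that degree. For each $\Fp$-rational $\ell\ne0$, formula (\ref{along}) shows that $\Delta_\ell^aQ'(.,\ell)$ has degree $<b$. Its part of degree $b$ is $(D^aP)(.,\ell)$. Since $D^aP$ is homogeneous of degree $a+b<p$ in $\ell$, we get $D^aP=0$. This contradicts step 1.

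Step 3: {\it The polynomial $Q(w+s\ell,\ell)$ has degree $\le a$ in $s$.}

By step 2 it equals $\sum_{m<p}s^mD^mQ/m!$ and has degree $<p$ in $(w,s)$. We may assume $a<p-1$. By formula (\ref{along}), $D^{a+1}Q$ vanishes for each rational $\ell$. It is homogeneous of degree $a+b+1\le p$ in $\ell$, so it is zero.

Now regard $Q$ as a section of ${\mathcal O}(a,b)$ on the open part $x_1\ne0$ of the flag variety $Y\subset{\mathbb P}^2\times{\mathbb P}^2$. The complement is an irreducible divisor. A general point of it lies on a curve $\xi={\rm const}$ not contained in it, and by step 3 the section has no pole on such a curve. Hence $Q$ extends to $Y$. As $Y$ is a hypersurface of bidegree $(1,1)$, the space $H^0(Y,{\mathcal O}(a,b))$ consists of the bihomogeneous polynomials modulo the multiples of $\xi(x)$, and its dimension is $d(a,b)$. The polynomial obtained from $Q$ agrees with $f$ where $x_1\ne0$, hence on ${\mathcal X}$.

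Conversely, for any element of $H^0(Y,{\mathcal O}(a,b))$ the associated polynomial $Q$ has degree $<p$ both in $w$ and in $\ell$. So a non-zero element does not vanish on ${\mathcal X}$.\epf

Let $\iota_1,\iota_2,\iota_{13}$ be the embeddings $\SL_2\to\SL_3$ belonging to $(e_1,e_2)$, $(e_2,e_3)$, $(e_1,e_3)$. Put $\nu(s)=\mat{1}{0}{s}{1}$. A function of $h\in\SL_2(\Fp)$, or of $h\in\SL_2(\Zp)$, is said to have {\it degree $a$} if it is a form of degree $a$ in the first column of $h$ mod $p$.

\begin{kor}\label{conseq} Let $a+b\le p-1$ and let $f$ have bidegree $(a,b)$.

(a) $h\mapsto f(\iota_{13}(h))$ has degree $a+b$.

(b) Write $f(\iota_1(h)\iota_2(\nu(s)))$ and $f(\iota_2(h)\iota_1(\nu(s)))$ as polynomials of degree $<p$ in $s$. As functions of $h$, their coefficients of $s$ have degree $a+1$ and $b+1$, respectively.

(c) Every non-zero $\SL_3(\Fp)$-stable space of functions of bidegree $(a,b)$ contains $x_1^a\xi_3^b$.
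\end{kor}

\pf The three matrices in (a) and (b) correspond to the pairs
$$(y,y\wedge e_2),\qquad(y,e_1\wedge e_2+s\,y\wedge e_3),\qquad(e_1+sy,e_1\wedge y),$$
where $y$ is the first column of $h$, placed in the respective plane. Substitute them into the polynomial of Proposition \ref{poly}. A space as in (c) contains a non-zero function fixed by the lower unipotent group, which is a $p$-group. This function is constant on $\{x_1=\xi_3=1\}$, so it is a multiple of $x_1^a\xi_3^b$.\epf

Let $[x]$ and $[\xi]$ denote the coordinatewise Teichm\"uller lifts. For $(x,\xi)\in{\mathcal X}$ put
$$c(x,\xi)=\frac{[\xi]([x])}{p}\bmod p.$$
This function is homogeneous of degree $1$ under scaling of $x$, and also of $\xi$.

\begin{lem}\label{carry} If $i,j\ge0$ and $i+j=p-2$, then the sum of $(x_1\xi_1)^i(x_3\xi_3)^jc(x,\xi)$ over all flags is non-zero.
\end{lem}

\pf For $p=2$ the sum counts the flags for which the supports of $x$ and $\xi$ have two common elements. There are nine of them. Let $p$ be odd. If some $x_l\xi_l$ is zero, then $c=0$, because $[-z]=-[z]$. In the other flags normalize $x_3=\xi_3=1$. Each value $t\ne0,-1$ of $x_1\xi_1$ is taken $(p-1)^2$ times, and
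$$c=\frac{[t]+1-[t+1]}{p}=-\sum_{l=1}^{p-1}\frac1p\binom pl t^l.$$
The right hand side vanishes at $t=0,-1$, so we may sum over all $t\in\Fp$. Since $1\le i+l\le2p-3$, only $l=p-1-i$ contributes. The sum is $\frac1p\binom{p}{p-1-i}\ne0$.\epf

\section{Supersingular modules in smooth representations I}
\label{sup1}

Let $\cO$ be the ring of integers of $F$, let $p_F$ be a prime element and let $v$ be the valuation with $v(p_F)=1$. Let $T\subset G$ be the diagonal torus. Let $I\subset\GL_n(\cO)$ be the group of matrices which are upper triangular mod $p_F$, and let $I_0$ be its maximal pro-$p$-subgroup. Both are normalized by
$$u=\begin{pmatrix}0&1_{n-1}\\p_F&0\end{pmatrix}.$$
For $1\le i<n$ let $\iota_i:\SL_2\to G$ be the embedding belonging to $(e_i,e_{i+1})$, and let $\iota_0$ belong to $(p_Fe_n,e_1)$. Then $u\iota_iu^{-1}=\iota_{i-1}$ for $i\in\Z/n$.

Put $X={\rm ind}_{I_0}^Gk$ and $\cH={\rm End}_G(X)^{\rm op}$. Let $G^0=\ker(v\circ\det)$, and let $X^0\subset X$ and $\cH_{\rm aff}\subset\cH$ be the parts supported on $G^0$. As $G=G^0\rtimes u^{\Z}$ we have $X=X^0\otimes_{\cH_{\rm aff}}\cH$. The algebra $\cH_{\rm aff}$ is generated by the Hecke operators which act on $I_0$-invariant vectors $m$ by
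$$m\mapsto tm\quad(t\in T\cap I),\qquad S_im=\sum_b\iota_i\mat{b}{-1}{1}{0}m\quad(i\in\Z/n).$$
Here $b$ runs through the Teichm\"uller representatives of ${\mathbb F}_q$.

{\it In the rest of this section and in section \ref{sup2} we assume $F=\Qp$ and $p_F=p$.}

A character $\chi$ of $\cH_{\rm aff}$ is given by the character $\theta$ through which $T\cap I$ acts, and by the values $\chi(S_i)$. By the quadratic relations (\cite{vi1}) we have $\chi(S_i)\in\{0,-1\}$, and $-1$ occurs only if $\theta$ is trivial on the $\iota_i({\rm diag}(z,z^{-1}))$. Hence there are unique integers $0\le a_i\le p-1$ with
$$\theta(\iota_i({\rm diag}(z,z^{-1})))=z^{a_i}\bmod p\quad(z\in\Zp^\times),\qquad\chi(S_i)=\epsilon(a_i).$$
The product over $i$ of these diagonal matrices is $1$, so $p-1$ divides $\sum_ia_i$.\medskip

{\bf Definition:} The {\it type} of $\chi$ is ${\bf a}=(a_0,\ldots,a_{n-1})$. The {\it level} of $\chi$, or of ${\bf a}$, is $\frac1{p-1}\sum_ia_i$.\medskip

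Whenever we speak of simple modules, we take $k=\overline{\mathbb F}_p$. A simple $\cH$-module $M$ is supersingular if and only if it contains a character of $\cH_{\rm aff}$ which is not a twist of the trivial or the sign character (\cite{ol2}), that is, one of level different from $0$ and $n$. As an $\cH_{\rm aff}$-module, $M$ is then a direct sum of conjugates of this character under powers of $u$. Their types are cyclic permutations of each other. Their common level is called the {\it level of $M$}.

Put $G'=\SL_n(\Qp)$, $I'=I\cap G'$ and $I_0'=I_0\cap G'$. Let $\cP({\bf a})$ be the space of functions $\phi:G'/I_0'\to k$ such that $h\mapsto\phi(g\iota_i(h))$, for $h\in\SL_2(\Zp)$, has degree $a_i$ for all $g\in G'$ and all $i\in\Z/n$. It is stable under left translations. Conjugation by $u$ permutes the $a_i$ cyclically.

\begin{lem}\label{dict} (a) Let $V$ be a smooth $G$-representation over $k$, let $m\in V^{I_0}$ be an eigenvector of $\cH_{\rm aff}$ of type ${\bf a}$, and let $\lambda$ be a linear form on $V$. Then $g\mapsto\lambda(gm)$ lies in $\cP({\bf a})$.

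(b) Let $M$ be a simple supersingular module containing a character $\chi$ of type ${\bf a}$. The following are equivalent: (i) $X\otimes_{\cH}M\ne0$; (ii) $M$ embeds into $V^{I_0}$ for some smooth $V$; (iii) $\cP({\bf a})\ne0$.
\end{lem}

\pf If $h$ has the columns $x,y$, then $h\mat{b}{-1}{1}{0}$ has the first column $y+bx$. So (a) follows from Lemma \ref{line}(b). The image of $M$ in $(X\otimes_{\cH}M)^{I_0}$ generates $X\otimes_{\cH}M$, so (i) implies (ii). By (a), (ii) implies (iii).

Let $0\ne\phi\in\cP({\bf a})$. The group $T\cap I'$ is generated by the $\iota_i({\rm diag}(z,z^{-1}))$, so we may extend $\phi$ to $G^0/I_0$ by $\phi(gt)=\theta(t)\phi(g)$ for $t\in T\cap I$. Conjugating $h$ by a diagonal matrix changes its first column linearly. So the extension satisfies the degree conditions at every $g\in G^0$. By Lemma \ref{line}(b) it defines a non-zero linear form on $X^0\otimes_{\cH_{\rm aff}}\chi$. This is a direct summand of $X^0\otimes_{\cH_{\rm aff}}M=X\otimes_{\cH}M$.\epf

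\begin{satz}\label{levelone} Let $n\ge3$. If ${\bf a}$ has level one, then $\cP({\bf a})=0$. Thus for no smooth representation $V$ of $\GL_n(\Qp)$ over $k$ does $V^{I_0}$ contain a character of $\cH_{\rm aff}$ of level one, and $X\otimes_{\cH}M=0$ for every simple supersingular $M$ of level one.
\end{satz}

\pf By Lemma \ref{dict} it suffices to prove the first assertion.

Step 1: {\it Reduction to $n=3$.}

Let $n\ge4$, $\phi\in\cP({\bf a})$ and $g\in G'$. On the upper left block $\SL_3(\Zp)$ the function $\phi(g\,.)$ has bidegree $(a_1,a_2)$. Consider the group $\SL_{n-1}(\Qp)$ acting on $e_1,e_3,\ldots,e_n$. By Corollary \ref{conseq}(a), the restriction of $\phi(g\,.)$ to this group lies in $\cP(a_0,a_1+a_2,a_3,\ldots,a_{n-1})$. By induction it is zero, so $\phi(g)=0$.

From now on $n=3$. After a cyclic permutation we may assume $a_0\ge1$. Let $\phi\in\cP({\bf a})$. For $g\in\SL_3(\Zp)$, and $h$ with first column $(\alpha,\beta)$ mod $p$, write
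$$\phi(g\iota_0(h))=\phi_0(g)\alpha^{a_0}+\phi_1(g)\alpha^{a_0-1}\beta+\cdots.$$
Thus $\phi_0$ is the restriction of $\phi$, a function on ${\mathcal X}=\SL_3(\Zp)/I_0'$ of bidegree $(a_1,a_2)$. The value $\phi_1(g)$ is the coefficient of $s$ in $\phi(g\iota_0(\nu(s)))$.

Step 2: {\it For $j\in I_0'$ we have}
\begin{gather}\phi_1(gj)=\phi_1(g)+a_0\,\frac{j_{31}}p\,\phi_0(g).\label{shift}\end{gather}

In the basis $(pe_3,e_1,e_2)$ the group $I_0'$ is again the standard pro-$p$-Iwahori subgroup, and $z=j_{31}/p$ is the $(1,2)$-entry of $j$. The elements of $I_0'$ with $z\equiv0$ mod $p$ form a subgroup normalized by $\iota_0(\SL_2(\Zp))$. Hence $j\iota_0(h)\in\iota_0(\mat{1}{z}{0}{1}h)I_0'$. So passing from $g$ to $gj$ replaces $\alpha$ by $\alpha+z\beta$.

Step 3: {\it For $i=1,2$ the function $h\mapsto\phi_1(g\iota_i(h))$ has degree $a_i+1$.}

The functions $y\mapsto\phi(guyu^{-1})$ and $y\mapsto\phi(gu^2yu^{-2})$ on $\SL_3(\Zp)$ have the bidegrees $(a_0,a_1)$ and $(a_2,a_0)$. Evaluate the first one at $y=\iota_2(h)\iota_1(\nu(s))$ and the second one at $y=\iota_1(h)\iota_2(\nu(s))$. This gives $\phi(g\iota_i(h)\iota_0(\nu(s)))$ for $i=1$ and $i=2$. Now use Corollary \ref{conseq}(b).

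Step 4: {\it For each polynomial $\omega$ of bidegree $(p-2-a_1,p-2-a_2)$, the sum of $\omega\, c\,\phi_0$ over all flags is zero.}

Given $(x,\xi)\in{\mathcal X}$, choose two representatives $g_1,g_2\in\SL_3(\Zp)$ of it with $e_3^*g_1^{-1}=[\xi]$ and $g_2e_1=[x]$. Put $\psi_i(x,\xi)=\phi_1(g_i)$. The element $j=g_1^{-1}g_2\in I_0'$ has $j_{31}=[\xi]([x])$. So formula (\ref{shift}) gives
\begin{gather}\psi_2-\psi_1=a_0\,c\,\phi_0.\label{cobound}\end{gather}
As $g_1$ and $g_2$ were chosen independently, this also shows that $\psi_1$ and $\psi_2$ are well defined.

Replacing $g_1$ by $g_1\iota_1(h)$ does not change $e_3^*g_1^{-1}$. By step 3, for fixed $\xi$ the function $\psi_1$ is therefore a form of degree $a_1+1$ in $x$. Likewise $g_2\iota_2(h)e_1=[x]$, so for fixed $x$ the function $\psi_2$ is a form of degree $a_2+1$ in $\xi$. By formula (\ref{cobound}), both are homogeneous of degrees $a_1+1$ and $a_2+1$ under scaling of $x$ and $\xi$. Hence $\omega\psi_1$ and $\omega\psi_2$ are functions on flags. By Lemma \ref{line}(a) the first has sum zero for each fixed $\xi$, and the second for each fixed $x$. Since $a_0\ne0$ in $k$, the claim follows.

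Finally suppose $\cP({\bf a})\ne0$. By left translation the $\phi_0$ form a non-zero $\SL_3(\Fp)$-stable space. By Corollary \ref{conseq}(c) we may choose $\phi$ with $\phi_0=x_1^{a_1}\xi_3^{a_2}$. Take $\omega=x_1^{a_0-1}x_3^{a_2}\xi_1^{a_0+a_1-1}$. Then $\omega\phi_0=(x_1\xi_1)^{p-2-a_2}(x_3\xi_3)^{a_2}$, and step 4 contradicts Lemma \ref{carry}.\epf

{\bf Remark:} For $p=2$ and ${\bf a}=(1,0,0)$ the argument can be seen directly. Take $k={\mathbb F}_2$. Then $\phi$ is a function on the lattices of volume $1$ in ${\mathbb Q}_2^3$. It has sum zero on any three of them which lie between lattices $A\subset B$ with $B/A\cong{\mathbb F}_2^2$. Suppose $\phi(L)=1$ for $L=\Z_2^3$. For each point $x$, the function $\phi$ is linear on the plane formed by the seven sublattices of index $2$ in $L+\frac12\Z_2[x]$. So there is a lift $\tilde x\in{\mathbb P}^2(\Z/4)$ such that $\phi$ vanishes exactly on those which contain $\frac12\tilde x$. Dually each line $\xi$ gets a lift $\tilde\xi$, and $\xi(x)=0$ implies $\tilde\xi(\tilde x)=0$. But the Fano plane does not lift to $\Z/4$: the diagonal points $(1,1,0)$, $(1,0,1)$, $(0,1,1)$ of the standard quadrangle have determinant $-2$.

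\section{Supersingular modules in smooth representations II}
\label{sup2}

Let $G=\GL_3(\Qp)$. The simple supersingular modules have level one or two, and $a_i\mapsto p-1-a_i$ exchanges the types of these two levels.

For a vertex $y=[L]$ of the building, a {\it $+$-neighbour} (resp. {\it $-$-neighbour}) of $y$ is the class of a sublattice (resp. superlattice) of $L$ of index $p$. Let $T_\pm[y]$ be the sum of the $\pm$-neighbours of $y$. These are commuting operators on the $k$-vector space with the vertices as a basis. Put $o=[\Zp^3]$. The next lemma belongs to the theory of the spherical universal module (\cite{bo}, \cite{gk2}); we include a proof.

\begin{lem}\label{spher} There is a $k$-valued function $\varphi$ on the vertices with $\varphi(o)=1$ whose sums over the $+$-neighbours and over the $-$-neighbours of each vertex are zero.
\end{lem}

\pf In an apartment through $o$, the vertices are the $\lambda\in\Z^3/\Z(1,1,1)$, the $\pm$-neighbours of $\lambda$ are the $\lambda\pm e_i$, and the distance from $o$ is $|\lambda|=\max\lambda_i-\min\lambda_i$. Call a $\pm$-neighbour $z$ of $y$ a {\it $\pm$-successor} if $|z|=|y|+1$. We need four facts.

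(1) For each sign, a vertex $z$ is the successor of at most one vertex. Indeed, if $z=[L]$ with $L\subset\Zp^3$ and $L\not\subset p\Zp^3$, the only candidates are $[L+p^{|z|-1}\Zp^3]$ and $[L\cap p\Zp^3]$, respectively.

(2) A vertex is not a $-$-successor exactly if $\min\lambda_i$ is attained more than once. Such a vertex has a $+$-successor with the same property. The same holds with the signs exchanged and with $\max$ in place of $\min$.

(3) If a $+$-successor $z'$ and a $-$-successor $z''$ of $y$ are adjacent, then some vertex is a $-$-successor of $z'$ and a $+$-successor of $z''$. In an apartment containing $o,y,z',z''$ take $z'+z''-y$.

(4) The successors of $y$ span a connected graph. Indeed, the link of $y$ is a projective plane. If the $\lambda_i$ are distinct, the successors are the points off a line $l_0$ and the lines missing a point $P_0\in l_0$. If exactly two $\lambda_i$ agree, they are, up to duality, the points other than $P_0$ and the lines missing $P_0$. If $y=o$, they are all points and lines.

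We must show that $[o]=T_+f_++T_-f_-$ has no finitely supported solution. Take one supported in $\{|y|\le R\}$ with $R$ minimal, and compare coefficients at distance $R+1$. By (1) and (2), $f_\pm$ vanishes at the vertices at distance $R$ which are not $\mp$-successors. In particular $R\ge1$. By (1), (3) and (4), for $|y|=R-1$ there is a scalar $h(y)$ such that $f_+=h(y)$ on the $-$-successors of $y$ and $f_-=-h(y)$ on its $+$-successors. Put $h=\sum_yh(y)[y]$. Then $(f_+-T_-h,f_-+T_+h)$ is a solution supported in $\{|y|\le R-1\}$, a contradiction.\epf

\begin{satz}\label{leveltwo} A simple supersingular module $M$ for $\GL_3(\Qp)$ embeds into $V^{I_0}$ for some smooth representation $V$ if and only if it has level two.
\end{satz}

\pf Let ${\bf b}$ have level two and put $a_i=p-1-b_i$. By Theorem \ref{levelone} and Lemma \ref{dict} it remains to show $\cP({\bf b})\ne0$.

Suppose first that at least two of the $a_i$ are non-zero. By \cite{bh} and Selberg's lemma, $G'$ has a discrete, cocompact, torsion free subgroup $\Gamma$. It meets each compact subgroup trivially. Put $C=|\Gamma\backslash G'/I'|$ and $N=p^2+p+1$.

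Let $\cF({\bf a})$ be the $C$-dimensional space of functions on $\Gamma\backslash G'/I_0'$ on which right translation by $\iota_i({\rm diag}(z,z^{-1}))$ acts by $z^{a_i}$ for all $i$. Let $\cF_i({\bf a})$ be the subspace defined by the degree condition for $\iota_i$. Define $\cF({\bf b})$ and $\cF_i({\bf b})$ in the same way. Summation over $\Gamma\backslash G'/I'$ is a perfect pairing between $\cF({\bf a})$ and $\cF({\bf b})$, and $\cF_i({\bf b})=\cF_i({\bf a})^\perp$ by Lemma \ref{line}(a).

An edge of the building lies in $p+1$ chambers and a vertex in $(p+1)N$ chambers. With Proposition \ref{poly} we get, for $i\ne j$,
$$\dim\cF_i({\bf a})=\frac{C(a_i+1)}{p+1},\qquad\dim(\cF_i({\bf a})\cap\cF_j({\bf a}))=\frac{C\,d(a_i,a_j)}{(p+1)N}.$$
The intersection of all three $\cF_i({\bf a})$ is zero by Theorem \ref{levelone}. For subspaces $A_0,A_1,A_2$ with intersection zero one has $\dim\sum_iA_i\le\sum_i\dim A_i-\sum_{i<j}\dim(A_i\cap A_j)$. Hence
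$$\dim\bigcap_i\cF_i({\bf b})=C-\dim\sum_i\cF_i({\bf a})\ge\frac{C}{(p+1)N}\Big(\sum_{i<j}d(a_i,a_j)-N\Big).$$
Using $\sum_ia_i=p-1$ one finds that the last bracket equals $\frac12\sum_{i<j}a_ia_j(a_i+a_j)$. This is positive, so $\cP({\bf b})\ne0$.

Up to a cyclic permutation, only ${\bf b}=(0,p-1,p-1)$ remains. Take $\varphi$ from Lemma \ref{spher}. For $g\in G'$ let $\phi(g)$ be the sum of $\varphi$ over the $p+1$ vertices adjacent to both $guo$ and $gu^2o$. Then $\phi$ is right invariant under $I'$ and under $\iota_0(\SL_2(\Zp))$.

For $i=1,2$, sum $\phi(g\iota_i(h))$ over $h$, with the first column of $h$ running through ${\mathbb P}^1(\Fp)$. Among the neighbours of $gu^io$ of the same sign as $go$, this counts $go$ exactly $p+1$ times and all the others once. So the sum is zero, and $\phi\in\cP({\bf b})$ by Lemma \ref{line}(a). If $\phi$ were zero, then $g\mapsto\varphi(go)$ would be a non-zero element of $\cP(p-1,0,0)$, again by Lemma \ref{line}(a). This is excluded by Theorem \ref{levelone}.\epf

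\section{Hecke lattices in degenerate principal series}
\label{lat1}

Let $F$ be arbitrary again. Let $K/\Qp$ be finite with absolute value $|.|$, ring of integers $\fo$, prime element $\pi$ and residue field $k$. Let $\eta:\cO^\times\to\fo^\times$ be a smooth character and let $\gamma\in K^\times$. We denote by $V(\eta,\gamma)$ the space of locally constant functions $f:F^n-\{0\}\to K$ on row vectors with
$$f(zx)=\eta(z)f(x)\quad(z\in\cO^\times),\qquad f(p_Fx)=\gamma^nf(x),$$
and we let $G$ act by $(gf)(x)=\gamma^{-v(\det g)}f(xg)$. This representation is induced from a character of a parabolic subgroup of type $(n-1,1)$. By \cite{zel} Theorem 4.2 it is absolutely irreducible unless $\eta=1$ and $\gamma^n\in\{1,q^n\}$. Integration over the primitive vectors in $\cO^n$ gives a perfect $G$-invariant pairing between $V(\eta,\gamma)$ and $V(\eta^{-1},q/\gamma)$.

The following is an instance of the criterion in \cite{dat}, but it has a short direct proof.

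\begin{lem}\label{locun} If $|q|\le|\gamma|\le1$, then $V(\eta,\gamma)$ is locally unitary.
\end{lem}

\pf Let $J$ be a compact open subgroup. After conjugation, $J\subset\GL_n(\cO)$. By restriction to primitive vectors, the spaces $V(\eta,\gamma)^J$ and $V(\eta^{-1},q/\gamma)^J$ become independent of $\gamma$. Fix $\fo$-valued elements $f$ and $f'$ of them, and let $T_g$ be the Hecke operator of $JgJ$.

The values of $T_gf$ at primitive vectors lie in $\fo[\gamma^{\pm1}]$, and those of $T_{g^{-1}}f'$ lie in $\fo[(q/\gamma)^{\pm1}]$, with $\gamma$ viewed as a variable. Hence
$$\langle T_gf,f'\rangle=\langle f,T_{g^{-1}}f'\rangle=\sum_mc_m\gamma^m$$
where $|c_m|$ and $|c_mq^m|$ are bounded by a constant depending only on $J$. The same bound holds for $|c_m\gamma^m|$. So the $T_g$ form a bounded set of operators on $V(\eta,\gamma)^J$, and the $\fo$-algebra which they span preserves a lattice.\epf

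Now let $\eta$ be tame, i.e. trivial on $1+p_F\cO$, and put $V=V(\eta,\gamma)$. Then $V^{I_0}$ has the basis $f_1,\ldots,f_n$, where $f_j$ is supported on $F^\times e_jI_0$ and $f_j(e_j)=1$. Following \cite{gk1} we rescale this basis. We put $\nabla(j)=j\cdot{\rm ord}_\pi(\gamma)$ and
$$L_\nabla=\bigoplus_j\fo\,\pi^{\nabla(j)}f_j=\bigoplus_j\fo\,g_j,\qquad g_j=\gamma^jf_j\quad(1\le j\le n).$$
The indices of the $g_j$ are read in $\Z/n$. Put $\kappa=1$ if $\eta=1$, and $\kappa=0$ otherwise.

\begin{lem}\label{lattice} (a) We have $ug_j=g_{j-1}$, and $tg_j=\eta(t_j)g_j$ for $t={\rm diag}(t_1,\ldots,t_n)\in T\cap I$. For $i\in\Z/n$ we have
$$S_ig_j=\left\{\begin{array}{l@{\quad:\quad}l}q\gamma^{-1}g_{i+1}+\kappa(q-1)g_i&j=i\\\eta(-1)\gamma\,g_i&j=i+1\\q\,g_j&\mbox{otherwise.}\end{array}\right.$$
Thus $L_\nabla$ is stable under the Hecke algebra if $|q|\le|\gamma|\le1$.

(b) If $F=\Qp$ and $|p|<|\gamma|<1$, then each $g_j$ spans a character of $\cH_{\rm aff}$ of level one in $L_\nabla\otimes_\fo k$.
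\end{lem}

\pf (a) We have $e_ju=e_{j+1}$ for $j<n$ and $e_nu=p_Fe_1$. Hence $uf_j=\gamma^{-1}f_{j-1}$ for $j>1$ and $uf_1=\gamma^{n-1}f_n$. The formula for $t$ is clear. For $f\in V^{I_0}$ and $1\le i<n$ we find
\begin{align*}(S_if)(e_i)&=\sum_bf(be_i-e_{i+1})=\kappa(q-1)f(e_i)+\eta(-1)f(e_{i+1}),\\(S_if)(e_{i+1})&=qf(e_i),\end{align*}
and $(S_if)(e_j)=qf(e_j)$ for the other $j$. This gives the formula for $i\ne0$. For $i=0$ use $S_0=uS_1u^{-1}$.

(b) Modulo $\pi$ we have $S_jg_j=-\kappa g_j$, and $S_ig_j=0$ for $i\ne j$. Write the reduction of $\eta$ as $z\mapsto z^a$ with $1\le a\le p-1$. Then $-\kappa=\epsilon(a)$. So the type of $g_j$ is given by $a_j=a$, $a_{j-1}=p-1-a$, and $a_i=0$ for the other $i$.\epf

\begin{satz}\label{nonorm} Let $F=\Qp$ and $n\ge3$, let $\eta$ be tame and let $|p|<|\gamma|<1$. Then $V(\eta,\gamma)$ is absolutely irreducible and locally unitary, but it admits no $G$-invariant norm.
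\end{satz}

\pf Only the last assertion is left. Put $L=\fo[G].L_\nabla\subset V$. The smooth representation $L/\pi L$ is generated by the images of the $g_j$. By Lemma \ref{lattice}(b) and Theorem \ref{levelone} these images are zero. Hence $L=\pi L$. But for a $G$-invariant norm the non-zero module $L$ would be bounded.\epf

\section{Invariant norms over general $p$-adic fields}
\label{lat2}

Put $d=[F:\Qp]$ and $e=v(p)$. For an $\cO$-lattice $\Lambda\subset F^m$ let $v(\Lambda)$ be the valuation of the determinant of a basis. A {\it line} in $\Lambda$ is an $\cO$-direct summand of rank one.

\begin{lem}\label{mult} Let $\Lambda\subset F^2$ be a lattice and let $0\ne P\in{\rm Sym}^m_{\Fp}(\Lambda/p\Lambda)$. For a line $\ell\subset\Lambda$ let $m_\ell$ be the largest integer such that $P$ lies in the $m_\ell$-th power of the ideal generated by $\ell/p\ell$. Then $m_\ell\le m/(p+1)$ for some $\ell$.
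\end{lem}

\pf We may assume $\Lambda=\cO^2$. Put $r=\min_\ell m_\ell$, $A=\cO/p\cO$ and $\overline A=A\otimes_{\Fp}\overline{\mathbb F}_p$. The $\Fp$-dual of $A$ is a free $A$-module of rank one. So we may view $P$ as a polynomial function of $(x,y)\in\overline A^2$. It vanishes to order $\ge r$ along $x=0$ and along $y=\lambda x$ for each $\lambda\in A$. The first property shows that its degree in $y$ is at most $m-r$.

The units are Zariski dense in $\overline A$, so there is a unit $x$ with $P(x,.)\ne0$. Then $z\mapsto P(x,zx)$ is a non-zero polynomial of degree $\le m-r$ in $d$ variables. It has multiplicity $\ge r$ at each point of $A\cong\Fp^d$. By the Schwartz--Zippel lemma with multiplicities (\cite{dkss}), the multiplicities of a non-zero polynomial of degree $\delta$ at the points of $\Fp^d$ add up to at most $\delta p^{d-1}$. Thus $rp\le m-r$.\epf

\begin{pro}\label{mink} In $C_c^\infty(F^2,\Fp)$, the characteristic function ${\bf 1}_{\cO^2}$ is a linear combination of functions ${\bf 1}_{y+\Lambda}$ with $y\in F^2$ and $v(\Lambda)<0$.
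\end{pro}

\pf Otherwise there is a linear form $\mu$ on $C_c^\infty(F^2,\Fp)$ which kills all these ${\bf 1}_{y+\Lambda}$, but not ${\bf 1}_{\cO^2}$. For a lattice $\Lambda$ its restriction $\mu_\Lambda$ lies in $\Fp[[\Lambda]]$, a power series ring in $2d$ variables. Let $m(\Lambda)$ be the order of this power series. We have $m(\cO^2)=0$. If $v(p^s\Lambda)<0$, then $\mu_\Lambda$ maps to zero in $\Fp[\Lambda/p^s\Lambda]$. So it lies in the ideal generated by the $p^s$-th powers of the variables, and
\begin{gather}m(\Lambda)\ge p^s\qquad\mbox{if }v(\Lambda)+2es<0.\label{lower}\end{gather}

{\it Claim: If $m(\Lambda)<\infty$, there is a lattice $\Lambda'$ with $v(\Lambda')=v(\Lambda)-e$ and}
$$m(\Lambda')\le\frac{2p}{p+1}\,m(\Lambda)+(p-1)d.$$

Let $P$ be the leading form of $\mu_\Lambda$, of degree $m=m(\Lambda)$. Choose $\ell$ as in Lemma \ref{mult}, write $\Lambda=\ell\oplus\ell'$ and put $\Lambda'=p^{-1}\ell\oplus\ell'$. Choosing $\Zp$-bases of $p^{-1}\ell$ and of $\ell'$, we get $d$-tuples of variables $Y$ and $Z$ with
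$$\Fp[[\Lambda]]=\Fp[[Y^p,Z]]\subset\Fp[[Y,Z]]=\Fp[[\Lambda']].$$
By the definition of $m_\ell$, the series $\mu_\Lambda$ contains a monomial $W$ whose degree in $(Y,Z)$ is $m+(p-1)m_\ell\le2pm/(p+1)$. Write
$$\mu_{\Lambda'}=\sum_\alpha(1+Y)^\alpha\mu_\alpha=\sum_\alpha Y^\alpha\mu'_\alpha$$
with $\alpha\in\{0,\ldots,p-1\}^d$ and $\mu_\alpha,\mu'_\alpha\in\Fp[[\Lambda]]$. The first sum is the decomposition according to the cosets of $\Lambda$, so $\mu_0=\mu_\Lambda$. As $\mu_0$ is an $\Fp$-linear combination of the $\mu'_\alpha$, some $\mu'_\alpha$ contains $W$. Then $\mu_{\Lambda'}$ contains $Y^\alpha W$, and the claim follows.

Apply the claim $2s+1$ times, beginning with $\cO^2$. We obtain a lattice $\Lambda$ with $v(\Lambda)=-(2s+1)e$ and $m(\Lambda)\le B\cdot(2p/(p+1))^{2s}$, where $B$ does not depend on $s$. Since $(2p/(p+1))^2<p$, this contradicts (\ref{lower}) for large $s$.\epf

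\begin{satz}\label{general} For each finite extension $F$ of $\Qp$ there is a real number $\rho$ with $|q|<\rho<1$ and the following property. For all $n\ge3$, all $K$, all smooth $\eta$ and all $\gamma$ with $\rho<|\gamma|<1$, the representation $V(\eta,\gamma)$ is absolutely irreducible and locally unitary, but it admits no $G$-invariant norm. (Here $|.|$ is normalized by $|p|=p^{-1}$.)
\end{satz}

\pf By Proposition \ref{mink} there is an identity of $\Z$-valued functions
\begin{gather}{\bf 1}_{\cO^2}=\sum_ic_i{\bf 1}_{y_i+\Lambda_i}+p\sum_jc'_j{\bf 1}_{y'_j+p_F^r\cO^2}\label{relation}\end{gather}
with finite sums, $c_i,c_j'\in\Z$, $v(\Lambda_i)<0$ and $r\ge1$. Put $\rho=|p|^{1/(2r)}$. By Lemma \ref{locun} and the remarks preceding it, only the assertion on norms needs a proof.

Through $y\mapsto(1,y)$ we view $C_c^\infty(F^{n-1},K)$ as the subspace of $V(\eta,\gamma)$ of functions supported in $\{x_1\ne0\}$. The element $\mat{1}{b}{0}{h}$, with $h\in\GL_{n-1}(F)$, sends $f(y)$ to $\gamma^{-v(\det h)}f(b+yh)$. A $G$-invariant norm therefore satisfies
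$$\|{\bf 1}_{y+\Lambda}\|=|\gamma|^{-v(\Lambda)}\,\|{\bf 1}_{\cO^{n-1}}\|$$
for all $y$ and all lattices $\Lambda\subset F^{n-1}$. Taking the tensor product of (\ref{relation}) with ${\bf 1}_{\cO^{n-3}}$ we get
$$\|{\bf 1}_{\cO^{n-1}}\|\le\max\{|\gamma|,\,|p|\cdot|\gamma|^{-2r}\}\cdot\|{\bf 1}_{\cO^{n-1}}\|.$$
The maximum is smaller than $1$, a contradiction.\epf

{\bf Remarks:} (1) Proposition \ref{mink} is false for the field ${\mathbb F}_q((t))$. The discrete subgroup $(t^{-1}{\mathbb F}_q[t^{-1}])^2$ has exactly one point in the standard lattice, while the number of its points in a coset of any lattice of larger volume is divisible by $p$.

(2) We do not determine the best value of $\rho$ for $F\ne\Qp$. Nor do we decide whether $X\otimes_{\cH}M$ can vanish for $F\ne\Qp$, or for modules of level $\ge2$ when $n\ge4$.

\end{document}
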